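\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Av}{\mathscr A}
\newcommand{\HH}{\mathscr H}

\title[Intermediate volume elements]{Positivity of the Canonical Bundle and Intermediate Volume Elements with Quasi-Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

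\begin{document}
\begin{abstract}
Let $M$ be a compact K\"ahler manifold of dimension $n$, and let
$1\leq p<n$. Suppose that $\Lambda^pT^{1,0}M$ has a Hermitian metric
inducing quasi-negative Ricci curvature on $p$-dimensional submanifolds.
We show that $K_M$ is ample, and that every subvariety of dimension at
least $p$ meeting the locus of strict negativity is of general type. In
particular, Ni's question on negative $k$-Ricci curvature has an
affirmative answer for arbitrary Hermitian metrics on compact K\"ahler
manifolds, even under quasi-negativity.
\end{abstract}
\maketitle

\section{Introduction}

Negative curvature restricts holomorphic maps into a complex manifold.
A negatively curved metric bounds the derivatives of discs, and a
negatively curved volume form bounds the Jacobians of equidimensional
maps. The $p$-dimensional intrinsic measures of Eisenman \cite{Eis70}
lie between these two cases. Each such restriction is expected to be
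reflected in the canonical bundle. Kobayashi conjectured that a compact
hyperbolic K\"ahler manifold has ample canonical bundle and that a
measure hyperbolic projective manifold is of general type \cite{Kob98}.
Lang predicted that all subvarieties of a hyperbolic projective manifold
are of general type \cite{Lan86}.

Much is now known for $p=1$. For K\"ahler metrics of negative or
quasi-negative holomorphic sectional curvature, ampleness is due to
Wu--Yau \cite{WY16}, Tosatti--Yang \cite{TY17} and Diverio--Trapani
\cite{DT19}. Guenancia \cite{Gue22} treated singular subvarieties in the
negative case. Following work of Tang \cite{Tang26} and Qin--Tian
\cite{QT26a}, Wan \cite{Wan26} proved ampleness for compact K\"ahler
manifolds with a quasi-negatively curved Hermitian metric. Kobayashi's
ampleness conjecture has been proved in \cite{OAI26}, and Qin and Tian
\cite{QT26b} have shown that compact hyperbolic spaces are of general
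type. These results concern the derivatives of discs. They do not cover
a hypothesis on $p$-dimensional Jacobians with $p\geq2$.

The curvature condition for intermediate $p$ is the following. A
\emph{$p$-volume element} on $M$ is a smooth Hermitian metric $h$ on
$\Lambda^pT^{1,0}M$. It restricts to a volume form on every locally
closed complex submanifold $Y$ of dimension $p$, and we write
$\Ric_h(Y)$ for the Ricci form of this volume form. Fix a K\"ahler form
$\omega_0$. We say that $h$ has \emph{quasi-negative curvature} if there
is a continuous function $\kappa\geq0$ on $M$, not identically zero,
such that
\begin{equation}\label{eq:hyp}
 \Ric_h(Y)\leq-\kappa\,\omega_0|_Y\qquad\text{for every }Y.
\end{equation}
If $M$ is compact and $\kappa>0$ everywhere, the Ahlfors--Schwarz lemma
shows that $M$ is $p$-measure hyperbolic. Criteria of this type were
studied by Graham--Wu \cite{GW85}, Demailly \cite{Dem97} and Ni
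\cite{Ni21}. The curvature form of the conjectures above is therefore
the following problem.

\begin{problem}\label{prob}
Let $M$ be a compact K\"ahler manifold of dimension $n>p$ with a
negatively curved $p$-volume element. Is $K_M$ ample? Is every
subvariety of dimension at least $p$ of general type?
\end{problem}

When $h$ is the $p$-th exterior power of a K\"ahler metric of negative
$p$-Ricci curvature, the first question is due to Ni \cite{Ni21}. Chu,
Lee and Tam \cite{CLT22} answered it, and they showed that $K_M$ is nef
and big when the $p$-Ricci curvature of a K\"ahler metric is
quasi-negative. To our knowledge this is the closest earlier result for
$2\leq p<n$. Its proof uses the K\"ahler symmetries of the curvature
tensor. A general $p$-volume element is not closed as a $(p,p)$-form,
and it need not be induced by any metric on the tangent bundle.

We settle Problem~\ref{prob} under the weaker assumption of
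quasi-negativity.

\begin{theorem}\label{thm:main}
Let $M$ be a connected compact K\"ahler manifold of dimension $n$, let
$1\leq p<n$, and let $h$ be a $p$-volume element satisfying
\eqref{eq:hyp} with $\kappa\geq0$ continuous and $\kappa\not\equiv0$.
Then:
\begin{enumerate}
\item $K_M$ is ample, and in particular $M$ is projective;
\item every irreducible subvariety of dimension at least $p$ that meets
$\{\kappa>0\}$ is of general type.
\end{enumerate}
\end{theorem}

The new cases are $2\leq p<n$. For $p=1$, part (1) is Wan's theorem.
Taking $h$ to be an exterior power gives the Hermitian form of Ni's
question; see Corollary~\ref{cor:kricci}.

The method comes from \cite{Wan26}. There the Chern--Lu identity is
symmetrized, so that the non-K\"ahler terms become exact, as in
\cite{QT26a}. The auxiliary K\"ahler metric $g$ is then chosen by
prescribing its volume form multiplied by the trace of $h$. This
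prevents the relevant measure from escaping the set where the curvature
is negative. For general $p$ we replace symmetrization by the
decomposition
\[
 T\otimes\Lambda^pT=\mathbb S\oplus\Lambda^{p+1}T.
\]
The curvature hypothesis controls the trace over $\mathbb S$, and the
trace over $\Lambda^{p+1}T$ integrates to zero.

The auxiliary equation has to be changed. Let $u$ be the trace of $h$
with respect to $\Lambda^pg$. For $p\geq2$ the mixed volume $u\,dV_g$
need not be log-concave in $g$, as the model expression
$\lambda_1\lambda_2+\lambda_3\lambda_4$ shows. The theory of Hessian
equations used in \cite{Wan26} is thus unavailable. We solve instead
\begin{equation}\label{eq:intro}
 (1+u)^{1/(p+1)}\,dV_g=e^b\,\Omega,
\end{equation}
where $\Omega$ is a given volume form and $b$ is an unknown constant.
With this exponent the equation is concave, and it has a K\"ahler
solution in every K\"ahler class. The same exponent makes the
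fourth-order terms cancel when the integrated identity is applied to the
conformal element $h/(1+u)$. The remaining error is bounded by an
intersection number, which is what allows us to treat singular
subvarieties.

Section~\ref{sec:curv} contains the conventions and the averaging
formula. Section~\ref{sec:int} derives the integrated identity and its
weighted form. In Section~\ref{sec:can} we solve \eqref{eq:intro} and
prove Theorem~\ref{thm:main}.

\section{Curvature conventions and flag averaging}\label{sec:curv}

In this section and the next, $Z$ is a connected compact complex
manifold of dimension $m>p$, with holomorphic tangent bundle $T$.
Hermitian forms on $T$ are identified with real $(1,1)$-forms. We put
$dd^c=\ii\partial\bar\partial$, and the Ricci form of a volume form with
local density $F$ is $-dd^c\log F$. For a K\"ahler metric $g$ with form
$\omega$, we write
\[
 dV=\frac{\omega^m}{m!},\qquad \Delta f=\tr_g dd^cf,\qquad
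 \langle\theta,\theta'\rangle=\tr(g^{-1}\theta\,g^{-1}\theta').
\]
Throughout the paper,
\[
 a=\frac1{p+1}.
\]

Let $h$ be a Hermitian metric on $\Lambda^pT$. If $Y$ is a
$p$-dimensional local submanifold and $\sigma$ is a local holomorphic
generator of $\Lambda^pT_Y$, then
$\Ric_h(Y)=-dd^c\log h(\sigma,\bar\sigma)$. Curvature decreases in
holomorphic subbundles, so the Chern curvature $R^h$ satisfies
\begin{equation}\label{eq:sub}
 \Ric_h(Y)(\xi,\bar\xi)\leq
 \frac{R^h(\xi,\bar\xi,\sigma,\bar\sigma)}{h(\sigma,\bar\sigma)},
 \qquad \xi\in T_Y.
\end{equation}
We also need degenerate forms. Let $h$ be a smooth semipositive
Hermitian form on $\Lambda^pT$, and let $\theta$ be a continuous real
$(1,1)$-form. We write $\Ric_h\leq\theta$ if there is a dense open set on
which $h$ is positive definite and $\Ric_h(Y)\leq\theta|_Y$ for all $Y$
in that set. By \eqref{eq:sub}, every Hermitian metric on $\Lambda^pT$
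satisfies $\Ric_h\leq C\omega$ for some $C$.

Let $e_1,\dots,e_m$ be a $g$-unitary basis. For an increasing
multi-index $I$, let $e_I$ be the corresponding wedge product, and put
$h_{I\bar J}=h(e_I,\bar e_J)$. Define a function $u$ and a Hermitian form
$\eta$ on $T$ by
\begin{equation}\label{eq:ueta}
 u=\sum_{|I|=p}h_{I\bar I},\qquad
 \eta(\xi,\bar\zeta)=\sum_{|J|=p-1}
 h\bigl(\xi\wedge e_J,\overline{\zeta\wedge e_J}\bigr).
\end{equation}
Both are independent of the basis and linear in $h$. Since
$\eta(e_i,\bar e_i)=\sum_{I\ni i}h_{I\bar I}$ in every unitary basis,
\begin{equation}\label{eq:eta}
 0\leq\eta\leq u\,g\qquad\text{when }h\geq0.
\end{equation}
If a Hermitian form $\beta$ on $T$ is diagonal in the basis, with entries
$\beta_i$, then the trace of $h$ with respect to $g+s\beta$ is
\begin{equation}\label{eq:us}
 u(g+s\beta)=\sum_Ih_{I\bar I}\prod_{i\in I}(1+s\beta_i)^{-1}.
\end{equation}
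In particular,
\begin{equation}\label{eq:var}
 \frac{d}{ds}\Big|_{s=0}u(g+s\beta)=-\langle\beta,\eta\rangle.
\end{equation}

The next lemma is the analogue for flags of Berger's averaging formula
\cite{Ber66}. Fix a point of $Z$, and let $\mathbb S$ be the kernel of
the wedge map $w:T\otimes\Lambda^pT\to\Lambda^{p+1}T$. For a Hermitian
form $Q$ on $T\otimes\Lambda^pT$, abbreviate $Q(v,\bar v)$ to $Q(v)$ and
set
\[
 \Av[Q]=(\dim\mathbb S)\int
 Q\bigl(v_1\otimes(v_1\wedge\dots\wedge v_p)\bigr).
\]
The integral is taken over all $g$-unitary bases $(v_1,\dots,v_m)$, with
respect to the invariant probability measure.

\begin{lemma}\label{lem:avg}
For $K=(k_1<\dots<k_{p+1})$, put
$\varepsilon_K=\sum_r(-1)^{r-1}e_{k_r}\otimes e_{K\setminus k_r}$. Then
\begin{equation}\label{eq:avg}
 \Av[Q]=\tr Q-a\sum_{|K|=p+1}Q(\varepsilon_K).
\end{equation}
In particular, for a Hermitian form $\theta$ on $T$,
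\begin{equation}\label{eq:avgprod}
 \Av[\theta\otimes h]=(1-a)\,u\tr_g\theta+a\langle\theta,\eta\rangle.
\end{equation}
\end{lemma}

\begin{proof}
By Pieri's rule, $\mathbb S$ is an irreducible $U(m)$-module. It contains
the unit vectors $v_1\otimes(v_1\wedge\dots\wedge v_p)$. The average of
the orthogonal projections onto these vectors is equivariant, is
supported on $\mathbb S$, and has trace one. Schur's lemma gives
$\Av[Q]=\tr(Q|_{\mathbb S})$. The vectors $\varepsilon_K=w^*e_K$ form an
orthogonal basis of $\mathbb S^\perp$, and $|\varepsilon_K|^2=p+1$. This
proves \eqref{eq:avg}.

For $Q=\theta\otimes h$, choose the basis so that $\theta$ is diagonal.
Then $\tr Q=u\tr_g\theta$, and
\[
 \sum_KQ(\varepsilon_K)=\sum_I\sum_{j\notin I}\theta_{j\bar j}h_{I\bar I}
 =u\tr_g\theta-\langle\theta,\eta\rangle.
\]
Substitution in \eqref{eq:avg} gives \eqref{eq:avgprod}.
\end{proof}

\section{An integrated Chern--Lu identity for exterior powers}
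\label{sec:int}

Here $g$ is K\"ahler and $h$ is any smooth Hermitian form on
$\Lambda^pT$. For $p=1$, Proposition~\ref{prop:id} below is a form of
the identity in \cite{QT26a} and \cite[Section~3]{Wan26}.

\subsection{The exact term}

At a point $x$, take $g$-normal holomorphic coordinates. Let $Q$ be the
Hermitian form on $T_x\otimes\Lambda^pT_x$ with entries
$\partial_i\partial_{\bar j}h_{I\bar J}(x)$, where $h_{I\bar J}$ now
denotes the coefficients in the coordinate frame. Put
\[
 \HH(h)=\Av[Q],\qquad D=\sum_{|K|=p+1}Q(\varepsilon_K).
\]
We associate with $h$ the real $(p,p)$-form
$\Theta=(\ii)^{p^2}\sum h_{I\bar J}\,dz^I\wedge d\bar z^J$.

\begin{lemma}\label{lem:stokes}
We have
\[
 D\,dV=dd^c\Theta\wedge\frac{\omega^{m-p-1}}{(m-p-1)!},
 \qquad\text{and hence}\qquad \int_ZD\,dV=0.
\]
\end{lemma}

\begin{proof}
Moving $d\bar z^j$ past $dz^I$ gives
\[
 dd^c\Theta=(\ii)^{(p+1)^2}\sum
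 \partial_i\partial_{\bar j}h_{I\bar J}\,
 dz^i\wedge dz^I\wedge d\bar z^j\wedge d\bar z^J.
\]
At $x$, the coefficient of $(\ii)^{(p+1)^2}dz^K\wedge d\bar z^K$ is
therefore $Q(\varepsilon_K)$. Wedging with $\omega^{m-p-1}/(m-p-1)!$ sums
these diagonal coefficients. The integral vanishes by Stokes' theorem,
because $d\omega=0$.
\end{proof}

\begin{proposition}\label{prop:id}
At every point,
\begin{equation}\label{eq:pointwise}
 \Delta u=\HH(h)+\langle\Ric(\omega),\eta\rangle+aD.
\end{equation}
Thus $\HH(h)$ is a well-defined smooth function, and
\begin{equation}\label{eq:id}
 \int_Z\bigl(\HH(h)+\langle\Ric(\omega),\eta\rangle\bigr)\,dV=0.
\end{equation}
\end{proposition}

\begin{proof}
At the centre of the normal coordinates, the first derivatives of $g$
vanish and
$\sum_i\partial_i\partial_{\bar i}g_{k\bar l}=-\Ric_{k\bar l}$. The chain
rule and \eqref{eq:var} give
$\Delta u=\tr Q+\langle\Ric(\omega),\eta\rangle$. By \eqref{eq:avg},
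$\tr Q=\HH(h)+aD$. This proves \eqref{eq:pointwise}, and \eqref{eq:id}
follows from Lemma~\ref{lem:stokes}.
\end{proof}

\subsection{Conformal weights}

\begin{proposition}\label{prop:weighted}
Suppose that $h\geq0$ and $\Ric_h\leq\theta$. For every smooth real
function $f$,
\begin{multline}\label{eq:weighted}
 \int_Ze^f\Bigl(\langle\Ric(\omega)+a\,dd^cf,\eta\rangle
 +(1-a)\,u\,\Delta f\Bigr)dV\\
 \leq\int_Ze^f\Bigl((1-a)\,u\tr_g\theta
 +a\langle\theta,\eta\rangle\Bigr)dV.
\end{multline}
\end{proposition}

\begin{proof}
Let $x$ lie in the dense open set on which the curvature bound holds.
Take normal coordinates at $x$ and a unitary basis $(v_i)$, extended by
constant coefficients. Let $Y$ be the linear subspace of the chart
spanned by $v_1,\dots,v_p$. Put $\xi=v_1$ and
$\sigma=v_1\wedge\dots\wedge v_p$. The function
$F=e^fh(\sigma,\bar\sigma)$ is positive, so at $x$
\[
 \partial_\xi\partial_{\bar\xi}F
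 \geq F\,\partial_\xi\partial_{\bar\xi}\log F
 =F\,\bigl(dd^cf-\Ric_h(Y)\bigr)(\xi,\bar\xi)
 \geq F\,(dd^cf-\theta)(\xi,\bar\xi).
\]
Averaging over the bases gives
\[
 \HH(e^fh)\geq e^f\Av\bigl[(dd^cf-\theta)\otimes h\bigr].
\]
By continuity this holds on all of $Z$. Now apply \eqref{eq:id} to
$e^fh$, and evaluate the average by \eqref{eq:avgprod}.
\end{proof}

\section{Positivity of the canonical bundle under quasi-negative curvature}
\label{sec:can}

From now on $M$, $\omega_0$, $h$ and $\kappa$ are as in
Theorem~\ref{thm:main}.

\subsection{Rational curves and nefness}

For $p\geq2$ we do not exclude rational curves. It is enough to know the
sign of $K_M$ on them.

\begin{lemma}\label{lem:nef}
Every nonconstant holomorphic map $\phi:\PP^1\to M$ satisfies
$\deg\phi^*K_M>0$. Moreover, $K_M$ is nef.
\end{lemma}

\begin{proof}
Let $L\subset\phi^*T^{1,0}M$ be the line subbundle generated by the image
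of $d\phi$. Its degree $d$ is at least $2$. Write
\[
 \phi^*T^{1,0}M/L=\bigoplus_{i=1}^{n-1}\mathcal O(d_i),
 \qquad d_1\geq\dots\geq d_{n-1},
\]
and let $E$ be the preimage of $\bigoplus_{i<p}\mathcal O(d_i)$. This is
a subbundle of rank $p$ containing $L$.

Near a point where $d\phi\neq0$, choose a holomorphic frame
$\phi',s_2,\dots,s_p$ of $E$. In a chart of $M$, the map
$(z,w)\mapsto\phi(z)+\sum_jw_js_j(z)$ parametrizes a $p$-dimensional
submanifold whose tangent space along $w=0$ is $E$. By \eqref{eq:hyp},
the function $\log|\phi'\wedge s_2\wedge\dots\wedge s_p|_h^2$ is
subharmonic. The curvature of $(\det E,h)$ is thus nonpositive where
$d\phi\neq0$, and by continuity everywhere. Hence
\[
 d+d_1+\dots+d_{p-1}\leq0.
\]
This is impossible for $p=1$. For $p\geq2$ it forces $d_{p-1}<0$, and then
$\deg\phi^*T^{1,0}M\leq(n-p)d_{p-1}<0$.

For nefness we follow \cite{Tang26}. Ou \cite[Theorem~1.1]{Ou25} proved
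that a compact K\"ahler manifold whose canonical bundle is not
pseudoeffective is uniruled. Such a manifold contains a free rational
curve, on which the canonical bundle has negative degree. Given Ou's
theorem in lower dimensions, Cao and H\"oring \cite[Theorem~1.3]{CH20}
produce a $K_M$-negative rational curve when $K_M$ is pseudoeffective but
not nef. The first part of the proof excludes both cases.
\end{proof}

\subsection{The auxiliary equation}

No sign condition on the curvature is needed in this subsection.

\begin{proposition}\label{prop:solve}
Let $(Z,\omega_1)$ be a connected compact K\"ahler manifold of dimension
$m>p$. Let $\tilde h$ be a Hermitian metric on $\Lambda^pT$, and let
$\Omega$ be a smooth positive volume form. There are a K\"ahler form
$\omega=\omega_1+dd^c\varphi$ and a constant $b$ such that
\begin{equation}\label{eq:aux}
 (1+u)^a\,dV=e^b\,\Omega,
\end{equation}
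where $u$ is the trace of $\tilde h$ with respect to $\Lambda^p\omega$.
\end{proposition}

\begin{proof}
Let $\Omega_*$ be the left side of \eqref{eq:aux} for $\omega=\omega_1$.
We use the continuity method with the volume forms
$\Omega_s=\Omega_*^{1-s}\Omega^s$, $0\leq s\leq1$. At $s=0$ the pair
$(\varphi,b)=(0,0)$ is a solution. In what follows, constants are
independent of $s$.

\emph{Openness.} By \eqref{eq:var}, the linearization of
$\log\det g+a\log(1+u)$ is
\[
 \mathcal L\psi=\Delta\psi-\frac{a}{1+u}\langle dd^c\psi,\eta\rangle.
\]
By \eqref{eq:eta}, its coefficient matrix lies between $(1-a)g^{-1}$ and
$g^{-1}$. The maximum principle shows that the kernel of $\mathcal L$
consists of the constants, and that its image contains no nonzero
constant. Since $\mathcal L$ has index zero, the map
$(\psi,c)\mapsto\mathcal L\psi-c$ is an isomorphism on H\"older spaces
once $\psi$ is normalized to have mean zero. The implicit function
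theorem gives openness.

\emph{Zeroth-order bounds.} Let $V=\int_ZdV$, which depends only on the
class. Since $u\,dV\leq C\omega_1^p\wedge\omega^{m-p}$,
\begin{equation}\label{eq:b}
 V\leq e^b\int_Z\Omega_s=\int_Z(1+u)^a\,dV\leq\int_Z(1+u)\,dV\leq C.
\end{equation}
So $b$ is bounded, and $dV\leq e^b\Omega_s\leq C\omega_1^m$. The uniform
estimate for the Monge--Amp\`ere equation \cite{Yau78,Kol98} bounds the
oscillation of $\varphi$ in terms of an upper bound for
$\omega^m/\omega_1^m$. Hence $\operatorname{osc}\varphi\leq C$.

\emph{Second-order bounds.} The identity map is a holomorphic section of
$\operatorname{Hom}\bigl((\Lambda^pT,\Lambda^pg),(\Lambda^pT,\tilde h)\bigr)$
with squared norm $u$. The Bochner formula, as in the Chern--Lu
inequality \cite{Lu68}, gives
\[
 \Delta u\geq\frac{|\partial u|^2}{u}
 +\langle\Ric(\omega),\eta\rangle-Cu\tr_g\omega_1,
\]
where $C$ bounds the Chern curvature of $\tilde h$. Therefore
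\[
 \Delta\log(1+u)\geq
 \frac{\langle\Ric(\omega),\eta\rangle}{1+u}-C\tr_g\omega_1.
\]
The equation gives $\Ric(\omega)=\Ric(\Omega_s)+a\,dd^c\log(1+u)$. Using
$\Ric(\Omega_s)\geq-C\omega_1$ and \eqref{eq:eta}, we obtain
\[
 \mathcal L\log(1+u)\geq-C_1\tr_g\omega_1.
\]
We also have $\mathcal L\varphi\leq m-(1-a)\tr_g\omega_1$. With
$N=(C_1+1)/(1-a)$, it follows that
\[
 \mathcal L\bigl(\log(1+u)-N\varphi\bigr)\geq\tr_g\omega_1-Nm.
\]
At a maximum point of $\log(1+u)-N\varphi$ we get $\tr_g\omega_1\leq Nm$,
so $u\leq C$ at that point. Since $\operatorname{osc}\varphi$ is bounded,
$u\leq C$ on $Z$.

Let $\lambda_1\geq\dots\geq\lambda_m>0$ be the eigenvalues of $\omega_1$
with respect to $g$. The bound on $u$ and the equation give
\[
 \lambda_1\cdots\lambda_p\leq C,\qquad
 C^{-1}\leq\lambda_1\cdots\lambda_m\leq C.
\]
As $m>p$, these imply that $\lambda_{p+1}$ is bounded below. The first
inequality then bounds $\lambda_1$ above, and the second bounds
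$\lambda_m$ below. Thus $C^{-1}\omega_1\leq\omega\leq C\omega_1$.

\emph{Concavity and higher regularity.} We check that
$g\mapsto\log\det g+a\log(1+u(g))$ is concave. Use \eqref{eq:us} along a
line $g+s\beta$, and regard the summand $1$ as the term with
$I=\emptyset$. The numbers $w_\emptyset=1/(1+u)$ and
$w_I=\tilde h_{I\bar I}/(1+u)$ are positive and sum to one. With
$\beta_I=\sum_{i\in I}\beta_i$,
\[
 \frac{d^2}{ds^2}\Big|_{s=0}\log(1+u)
 =\sum_Iw_I\Bigl(\beta_I^2+\sum_{i\in I}\beta_i^2\Bigr)
 -\Bigl(\sum_Iw_I\beta_I\Bigr)^2
 \leq(p+1)\sum_{i=1}^m\beta_i^2.
\]
The second derivative of $\log\det$ is $-\sum_i\beta_i^2$, and
$a(p+1)=1$. This proves concavity.

The operator is therefore concave and uniformly elliptic on the convex
set $C^{-1}\omega_1\leq\omega\leq C\omega_1$, and it depends smoothly on
the point. For such an equation, bounds on $\varphi$ and $dd^c\varphi$
give a $C^{2,\alpha}$ bound, by the complex Evans--Krylov theorem
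\cite[Theorem~1.2]{TWWY15}. Schauder estimates then bound all higher
derivatives, and closedness follows.
\end{proof}

\subsection{The integrated estimate}\label{sub:data}

To prove both parts of Theorem~\ref{thm:main} at once, we fix the
following data.
\begin{itemize}
\item A connected compact K\"ahler manifold $Z$ of dimension $m>p$, and a
K\"ahler class $A$ on $Z$. We put $V=A^m/m!$.
\item A holomorphic map $\pi:Z\to M$ whose immersion locus $Z^\circ$ is
nonempty. We put $\nu=\pi^*\omega_0^m/m!$, and we write $\kappa$ also for
$\kappa\circ\pi$.
\item A volume form $\Omega_Z=|s|^{2/\ell}\Omega'$. Here $\Omega'$ is
smooth and positive, $\ell$ is a positive integer, and $s\not\equiv0$ is
a holomorphic section of a Hermitian line bundle.
\item A smooth closed form $\tau\geq0$ of type $(1,1)$ with
$\Ric(\Omega_Z)\leq\tau$ on $\{s\neq0\}$.
\end{itemize}

Choose a K\"ahler form $\omega_1\in A$, and put $h_1=\Lambda^p\omega_1$.
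For $0<\delta\leq1$, set
\[
 h_\delta=\pi^*h+\delta h_1,\qquad
 \Omega_\delta=(|s|^2+\delta)^{1/\ell}\Omega'.
\]
Proposition~\ref{prop:solve} gives a K\"ahler form
$\omega=\omega_1+dd^c\varphi$ and a constant $b$, both depending on
$\delta$, with
\begin{equation}\label{eq:auxdelta}
 (1+u)^a\,dV=e^b\,\Omega_\delta.
\end{equation}
Here $u$ and $\eta$ belong to $h_\delta$. Let $u_0$ and $u_1$ be the
traces of $\pi^*h$ and $h_1$, so that $u=u_0+\delta u_1$.

\begin{lemma}\label{lem:estimate}
As $\delta\to0$,
\begin{equation}\label{eq:estimate}
 (1-a)\int_Z\frac{\kappa\,u_0}{1+u}\tr_g(\pi^*\omega_0)\,dV
 \leq\frac{\bigl(2\pi c_1(K_Z)+[\tau]\bigr)\cdot A^{m-1}}{(m-1)!}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on the data above, but not on
$\delta$. We have $\Ric_{\pi^*h}\leq-\kappa\,\pi^*\omega_0$ and
$\Ric_{\delta h_1}\leq C\omega_1$. Apply Proposition~\ref{prop:weighted}
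to $\pi^*h$ and to $\delta h_1$, with the same function
\[
 f=-\log(1+u),
\]
and add the two inequalities. By \eqref{eq:auxdelta},
$\Ric(\omega)+a\,dd^cf=\Ric(\Omega_\delta)$. Integration by parts gives
\[
 \int_Ze^fu\,\Delta f\,dV=\int_Z\frac{|\partial u|^2}{(1+u)^3}\,dV\geq0.
\]
Using \eqref{eq:eta} on the right side of \eqref{eq:weighted}, we find
that the left side of \eqref{eq:estimate} is at most
\begin{equation}\label{eq:two}
 -\int_Z\frac{\langle\Ric(\Omega_\delta),\eta\rangle}{1+u}\,dV
 +C\int_Z\frac{\delta u_1}{1+u}\tr_g\omega_1\,dV.
\end{equation}

Let $\lambda\geq0$ be the least eigenvalue of $\pi^*h$ with respect to
$h_1$. It is continuous on $Z$ and positive on $Z^\circ$. Put
\[
 \zeta_\delta=\frac{\delta}{\lambda+\delta}+\frac{\delta}{|s|^2+\delta}.
\]
Since $u\geq(\lambda+\delta)u_1$, we have
$\delta u_1/(1+u)\leq\zeta_\delta$. If $R$ is the curvature form of the
line bundle of $s$, then
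\[
 dd^c\log(|s|^2+\delta)\geq-R+\frac{\delta}{|s|^2+\delta}R.
\]
The assumption on $\tau$ says that $\tau-\Ric(\Omega')-R/\ell\geq0$.
Hence, for a suitable $C$,
\[
 \chi:=\tau-\Ric(\Omega_\delta)+C\zeta_\delta\,\omega_1\geq0.
\]
As $-\Ric(\Omega_\delta)\leq\chi$, inequality \eqref{eq:eta} bounds the
first term of \eqref{eq:two} by $\int_Z\tr_g\chi\,dV$. The closed form
$\tau-\Ric(\Omega_\delta)$ represents $2\pi c_1(K_Z)+[\tau]$. It
therefore remains to prove that
\begin{equation}\label{eq:error}
 \int_Z\zeta_\delta\,\omega_1\wedge\omega^{m-1}\longrightarrow0.
\end{equation}

We have $h_\delta\leq Ch_1$ and $\Omega_\delta\geq\Omega_Z$, so the
argument for \eqref{eq:b} bounds $e^b$ above independently of $\delta$.
Then $dV\leq C\Omega'$, and so $\operatorname{osc}\varphi\leq C$. The set
$S=(Z\setminus Z^\circ)\cup\{s=0\}$ is a proper analytic subset. In a
coordinate ball, let $F\not\equiv0$ be a holomorphic function vanishing
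on $S$. The Chern--Levine--Nirenberg inequality
\cite[Chapter~III, Proposition~3.11]{Dem12} bounds the integral of
$\bigl|\log|F|\bigr|\,\omega_1\wedge\omega^{m-1}$ over a smaller ball, in
terms of $\|\log|F|\|_{L^1}$ and the sup norm of a local potential of
$\omega$. Thus the mass of $\omega_1\wedge\omega^{m-1}$ on a small
neighborhood of $S$ is small, uniformly in $\delta$. The total mass is
$A^m$. Finally, $0\leq\zeta_\delta\leq2$, and $\zeta_\delta\to0$
uniformly away from any neighborhood of $S$. This proves
\eqref{eq:error}.
\end{proof}

\subsection{Uniform volume control}

The equation now converts the integrated estimate into a lower bound for
the volume. The bound does not depend on the model $Z$.

\begin{proposition}\label{prop:volume}
For every $B\geq1$ there is a constant $c>0$, depending only on $B$, $m$
and $(M,\omega_0,h)$, with the following property. Suppose that the data
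of Section~\ref{sub:data} satisfy
\begin{equation}\label{eq:condA}
 \int_Z\Omega_Z\leq B,\qquad
 \bigl(2\pi c_1(K_Z)+[\tau]\bigr)\cdot A^{m-1}\leq B\,A^m,
\end{equation}
and that there is a compact set $W\subset Z^\circ$ with
\begin{equation}\label{eq:condW}
 \nu(W)\geq B^{-1},\qquad
 \kappa\geq B^{-1}\quad\text{and}\quad\Omega_Z\geq B^{-1}\nu
 \quad\text{on }W.
\end{equation}
Then $A^m\geq c$.
\end{proposition}

\begin{proof}
Fix $\delta$ so small that $\int_Z\Omega_\delta\leq2B$, that
$\delta h_1\leq\pi^*h$ on $W$, and that the error in \eqref{eq:estimate}
is at most $V$. Equation \eqref{eq:auxdelta} gives $V\leq2Be^b$. Thus
\begin{equation}\label{eq:upper}
 (1-a)\int_W\frac{\kappa\,u_0}{1+u}\tr_g(\pi^*\omega_0)\,dV
 \leq(mB+1)V\leq2B(mB+1)\,e^b.
\end{equation}

Choose $C_0$ with
$C_0^{-1}\Lambda^p\omega_0\leq h\leq C_0\Lambda^p\omega_0$ on $M$. Let
$\sigma_p$ be the $p$-th elementary symmetric function of the
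eigenvalues of $\pi^*\omega_0$ with respect to $g$. On $W$ we have
$C_0^{-1}\sigma_p\leq u_0\leq C_0\sigma_p$ and $u_0\leq u\leq2u_0$. The
inequalities $\sigma_p\leq(\tr_g\pi^*\omega_0)^p$ and
$\sigma_p\geq(\nu/dV)^{p/m}$ then give
\begin{equation}\label{eq:traces}
 \tr_g(\pi^*\omega_0)\geq\Bigl(\frac{u}{2C_0}\Bigr)^{1/p},
 \qquad
 u\geq C_0^{-1}\Bigl(\frac{\nu}{dV}\Bigr)^{p/m}.
\end{equation}

Let $W'$ be the subset of $W$ on which $dV\leq2BV\nu$. Since
$\int_ZdV=V$, its complement in $W$ has $\nu$-measure at most $1/(2B)$.
Hence $\nu(W')\geq1/(2B)$. On $W'$,
\[
 u\geq\Lambda:=C_0^{-1}(2BV)^{-p/m}.
\]
It suffices to bound $\Lambda$ from above, so we may assume
$\Lambda\geq1$. Then on $W'$ we have $u_0/(1+u)\geq1/4$ and
\[
 dV=e^b(1+u)^{-a}\Omega_\delta\geq B^{-1}e^b(2u)^{-a}\nu.
\]
Together with \eqref{eq:traces}, this bounds the left side of
\eqref{eq:upper} below by
\[
 c_1e^b\int_{W'}u^{1/p-a}\,\nu\geq\frac{c_1}{2B}\,e^b\Lambda^{1/p-a},
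\]
where $c_1>0$ depends only on $B$, $p$ and $C_0$. The factor $e^b$
cancels. Since $1/p-a>0$, we obtain the required bound on $\Lambda$.
\end{proof}

To verify \eqref{eq:condW} we use a standard fact. On a compact K\"ahler
manifold, the functions $v$ with $dd^cv\geq-C\omega$ and $\sup v=0$ form
a bounded set in $L^1$. Consequently, for a fixed nonempty open set $G$,
there is a constant $C'$ such that every such $v$ satisfies
\begin{equation}\label{eq:half}
 v\geq-C'\quad\text{on a subset of $G$ of at least half its volume.}
\end{equation}

\subsection{From positive volume to ampleness}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Put $\Omega=\omega_0^n/n!$ and $\alpha=2\pi c_1(K_M)$. By
Lemma~\ref{lem:nef}, the class $A_t=\alpha+t[\omega_0]$ is K\"ahler for
$0<t\leq1$. Choose a smooth function $v_t$ with
\[
 -\Ric(\Omega)+t\omega_0+dd^cv_t>0,\qquad\sup_Mv_t=0.
\]
Apply Proposition~\ref{prop:volume} with
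\[
 Z=M,\quad\pi=\mathrm{id},\quad A=A_t,\quad s=1,\quad
 \Omega_Z=e^{v_t}\Omega,\quad\tau=t\omega_0.
\]
Condition \eqref{eq:condA} holds because $v_t\leq0$ and
$\alpha+[\tau]=A_t$. Condition \eqref{eq:condW} follows from
\eqref{eq:half}, applied to a ball on which $\kappa$ has a positive lower
bound. The constant $B$ is independent of $t$. Hence $A_t^n\geq c$, and
in the limit $\alpha^n>0$.

A nef class with positive top self-intersection contains a K\"ahler
current \cite[Theorem~0.5]{DP04}, so $K_M$ is big. Thus $M$ is Moishezon
and K\"ahler, and therefore projective.

Write $K_M\sim_{\mathbb Q}H+E$ with $H$ ample and $E$ effective. Choose a
rational $\epsilon>0$ such that $(M,\epsilon E)$ is klt. If $K_M$ were
not ample, Kleiman's criterion would give a nonzero class
$z\in\overline{NE}(M)$ with $K_M\cdot z=0$. Then
$(K_M+\epsilon E)\cdot z=-\epsilon H\cdot z<0$. By the cone theorem
\cite[Theorem~3.7]{KM98}, we can write $z=z'+\sum c_iC_i$, where
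$z'\in\overline{NE}(M)$ satisfies $(K_M+\epsilon E)\cdot z'\geq0$, the
$c_i$ are positive, and the $C_i$ are rational curves. At least one $C_i$
occurs. Since $K_M$ is nef, $K_M\cdot C_i=0$, which contradicts
Lemma~\ref{lem:nef}.
\end{proof}

\subsection{Subvarieties}

The canonical bundle of a resolution need not be nef. We pass to log
canonical models, an idea used by Guenancia \cite{Gue22} for $p=1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $X$ be an irreducible subvariety of dimension $m\geq p$ meeting
$\{\kappa>0\}$. By part (1), it has a projective resolution
$\pi_0:Z_0\to X\subset M$. Put $K=K_{Z_0}$. Fix a ball $G\subset Z_0$ on
whose closure $\pi_0$ is an immersion and $\kappa>0$.

If $m=p$, then $\pi_0^*h$ is a volume form with zeros. The logarithm of
its local density is plurisubharmonic by \eqref{eq:hyp}. It therefore
defines a singular metric on $K$ whose curvature current is positive, and
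is smooth and strictly positive on $G$. A line bundle is big if it has a
positive curvature current whose absolutely continuous part has positive
top integral \cite[Theorem~1.2]{Bou02}. So $K$ is big.

Now let $m>p$, and suppose that $K$ is not big. Fix an ample divisor $H$,
a K\"ahler curvature form $\omega_H\in2\pi c_1(H)$, and a smooth positive
volume form $\Omega$ on $Z_0$. Let
\[
 t_0=\inf\{t:K+tH\text{ is big}\}\geq0.
\]
The volume function is continuous \cite[Theorem~2.2.44]{Laz04} and
vanishes on the boundary of the big cone. So $\vol(K+tH)\to0$ as
$t\downarrow t_0$.

Let $t\in(t_0,t_0+1]$ be rational, and choose
$\Delta_t\sim_{\mathbb Q}tH$ with $(Z_0,\Delta_t)$ klt. Since
$K+\Delta_t$ is big, the pair has a log canonical model $Z_c$
\cite[Theorem~1.2]{BCHM10}. The map $Z_0\dashrightarrow Z_c$ is
birational, and its inverse contracts no divisor. On a smooth projective
common resolution $\rho:Z\to Z_0$, $q:Z\to Z_c$, we have
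\[
 \rho^*(K+tH)\sim_{\mathbb Q}P+N_0,
\]
where $P$ is the pullback of an ample $\mathbb Q$-divisor on $Z_c$ and
$N_0$ is effective and $q$-exceptional. Every $\rho$-exceptional divisor
is $q$-exceptional, so $N=N_0+K_{Z/Z_0}$ is also effective and
$q$-exceptional. Consequently,
\begin{equation}\label{eq:orth}
 (K_Z+t\rho^*H)\cdot P^{m-1}=(P+N)\cdot P^{m-1}=P^m=\vol(K+tH)>0.
\end{equation}

Take $\ell$ sufficiently divisible, and let $(s_j)$ be a basis of
$H^0(Z_0,\ell(K+tH))$. Measure these sections with the metrics given by
$\Omega$ and $\omega_H$, and set
\[
 v_t=\frac1\ell\log\sum_j|s_j|^2+\text{const},\qquad\sup_{Z_0}v_t=0.
\]
Then $-\Ric(\Omega)+t\omega_H+dd^cv_t\geq0$. The fixed part of the
pulled-back linear system is $\ell N_0$, and its moving part $|\ell P|$
is free. Hence
\[
 \Omega_Z:=\rho^*(e^{v_t}\Omega)=|s|^{2/\ell}\Omega',
\]
where $s$ is the canonical section of $\mathcal O(\ell N)$ and $\Omega'$
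is smooth and positive. On $\{s\neq0\}$ we have
$\Ric(\Omega_Z)\leq\tau:=t\rho^*\omega_H$.

Put $\pi=\pi_0\circ\rho$ and $A=2\pi c_1(P+\epsilon H')$, where $H'$ is
ample on $Z$. By \eqref{eq:orth}, for all small $\epsilon>0$,
\[
 \bigl(2\pi c_1(K_Z)+[\tau]\bigr)\cdot A^{m-1}\leq2A^m.
\]
Also $\int_Z\Omega_Z\leq\int_{Z_0}\Omega$. By \eqref{eq:half}, $v_t$ has
a lower bound independent of $t$ on half of $G$. Since $\rho$ is an
isomorphism outside a set of measure zero, this half contains a compact
set, of at least a quarter of the volume of $G$, over which $\rho$ is an
isomorphism. Let $W$ be its preimage. Then \eqref{eq:condA} and
\eqref{eq:condW} hold with $B$ independent of $t$ and $\epsilon$.

Proposition~\ref{prop:volume} gives $A^m\geq c$. Letting $\epsilon\to0$,
we obtain $(2\pi)^m\vol(K+tH)\geq c$. This is a contradiction as
$t\downarrow t_0$.
\end{proof}

For a Hermitian metric $\gamma$ on $T^{1,0}M$, a $k$-plane $\Sigma$ with
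unitary basis $e_1,\dots,e_k$, and a vector $\xi\in\Sigma$, the Chern
$k$-Ricci curvature is
\[
 \Ric_k(\Sigma,\xi)=\sum_{j=1}^kR^\gamma(\xi,\bar\xi,e_j,\bar e_j).
\]
The first two arguments of $R^\gamma$ are the form indices. For K\"ahler
metrics this is Ni's definition \cite{Ni21}.

\begin{corollary}\label{cor:kricci}
Let $M$ be a connected compact K\"ahler manifold of dimension $n$, and
let $1\leq k<n$. Suppose that a Hermitian metric on $M$ has $\Ric_k\leq0$
everywhere, and $\Ric_k(\Sigma,\xi)<0$ for all $\Sigma$ and all
$0\neq\xi\in\Sigma$ at some point $x$. Then $K_M$ is ample, and $M$
admits a K\"ahler--Einstein metric of negative Ricci curvature. Every
irreducible subvariety through $x$ of dimension at least $k$ is of
general type.
\end{corollary}

\begin{proof}
For $h=\Lambda^k\gamma$, the right side of \eqref{eq:sub} is
$\Ric_k(\Sigma,\xi)$. Thus \eqref{eq:hyp} holds with $-\kappa$ equal to
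the pointwise maximum of $\Ric_k(\Sigma,\xi)$ over all flags with
$|\xi|_{\omega_0}=1$. Apply Theorem~\ref{thm:main} and the Aubin--Yau
theorem \cite{Aub78,Yau78}.
\end{proof}

\begin{remark}
The restriction $p<n$ is necessary for ampleness. If $K_M$ is semiample
and big but not ample, a pluricanonical morphism gives a volume form with
quasi-negative Ricci curvature.
\end{remark}

\begin{remark}
Proposition~\ref{prop:id} uses that $h$ is a Hermitian form on
$\Lambda^pT$, so the proof does not cover general Finsler volume
elements. Nor does it decide Kobayashi's conjecture for measure
hyperbolic manifolds on which no curvature condition is assumed.
\end{remark}

\end{document}
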